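\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\re{{\mathbb R}}
\def\F{{\mathbb F}}
\def\G{{\mathcal G}}
\def\st{\operatorname{st}}

\begin{document}
\title{Ricci curvature, Betti numbers and entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $(M^n,g)$ is a closed simply connected manifold with Ricci curvature $\geq-(n-1)$ and diameter $\leq D$, then for every field $\F$
\[\dim H_*(M,\F)\leq \exp\big(C(n,D)(1+h_{top}(g))\big),\]
where $h_{top}(g)$ is the topological entropy of the geodesic flow. If $h_{top}(g)<1/C(n,D)$, then $M$ is rationally elliptic. No formality and no volume bound are assumed. It follows that the conclusions of the conjectures of Bott and Gromov hold for closed manifolds of non-negative Ricci curvature whose entropy is small relative to their diameter.
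\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a smooth closed connected Riemannian manifold, $n\geq2$, with Ricci curvature $r$ and diameter $d$. Gromov \cite{G2} bounded the Betti numbers of $M$ in terms of $n$, $d$ and a lower bound for the sectional curvature. For non-negative sectional curvature he conjectured that their sum is at most $2^n$. Bott's conjecture predicts that such an $M$, if simply connected, is {\it rationally elliptic}, that is, $\pi_*(M)\otimes\Q$ is finite dimensional. Sha and Yang \cite{SY} showed that the theorem and both conjectures fail for Ricci curvature.

Paternain and Petean \cite{PP} found that the topological entropy $h_{top}(g)$ of the geodesic flow can make up for this failure. If $M$ is simply connected and formal, and $r\geq\delta g$ with $\delta>0$, they proved
\[\dim H_*(M,\Q)\leq\Big[1+\exp\Big(\pi\,h_{top}(g)\sqrt{(n-1)/\delta}\Big)\Big]^n.\]
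Their obstructions to Einstein metrics of non-negative curvature come from this estimate and the inequalities behind it. Positivity of $r$ enters through Myers' theorem, following Berger and Bott \cite{BB}; see also Babenko \cite{Ba}. Formality and rational coefficients enter through a theorem of F\'elix and Thomas \cite{FT}.

Our main result removes all three restrictions. For a field $\F$ and $M$ simply connected, let $R_\F$ be the radius of convergence of
\[\sum_{k\geq0}\dim H_k(\Omega M,\F)\,t^k,\]
where $\Omega M$ is the based loop space. Infinitely many coefficients are non-zero, so $R_\F\leq1$.

\medskip
\noindent{\bf Theorem A.} {\it Given $n$ and $D$ there is a constant $C$ with the following property. Let $(M^n,g)$ be closed and simply connected, with $r\geq-(n-1)g$ and $d\leq D$. Then for every field $\F$:
\begin{enumerate}
\item $-\log R_\F\leq C\,h_{top}(g)$;
\item $\dim H_*(M,\F)\leq\exp\big(C(1+h_{top}(g))\big)$;
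\item if $h_{top}(g)<1/C$, then $M$ is rationally elliptic.
\end{enumerate}}
\medskip

Thus in Gromov's theorem for simply connected manifolds, the sectional curvature bound can be traded for a Ricci bound and an entropy bound. In particular, a sequence of metrics with $r\geq0$, bounded diameter and unbounded Betti numbers, such as those of \cite{SY} after rescaling, must have unbounded entropy. When $r\geq0$ the fundamental group can be arbitrary.

\medskip
\noindent{\bf Corollary 1.} {\it There is a constant $C=C(n)$ such that every closed $(M^n,g)$ with $r\geq0$ satisfies
\[\dim H_*(M,\Q)\leq\exp\big(C(1+d\,h_{top}(g))\big).\]
If $d\,h_{top}(g)<1/C$, then the universal covering of $M$ has finite dimensional rational homotopy and $\dim H_*(M,\Q)\leq2^n$.}
\medskip

Part (2) holds with one constant for all fields, so it also controls the number of generators of the torsion.

\medskip
\noindent{\bf Corollary 2.} {\it Consider the closed simply connected $n$-manifolds that admit a metric with $r\geq-(n-1)g$, $d\leq D$ and $h_{top}(g)\leq H$. If $n\geq6$, each of them has a Morse function with at most $\exp(C(n,D)(1+H))$ critical points. If $n=4$, they fall into finitely many homeomorphism types.}
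\medskip

As observed in \cite{PP}, every metric on a $K3$ surface has positive entropy. For Ricci flat metrics this now holds uniformly, including along collapsing sequences.

\medskip
\noindent{\bf Corollary 3.} {\it There is a constant $c>0$ such that $d\,h_{top}(g)\geq c$ for every Ricci flat metric $g$ on a $K3$ surface.}
\medskip

We do not prove the conjectures of Bott and Gromov themselves, since non-negative sectional curvature does not make the entropy small. Our constants come from a compactness argument and are not explicit. We also do not know whether (2) holds for arbitrary fundamental groups.

The proof of Theorem A has an algebraic part and a geometric part. The algebraic part, in Section 2, bounds the Betti numbers of any simply connected finite complex in terms of its dimension and $R_\F$. The geometric part replaces Myers' theorem and is proved in Section 3.

\medskip
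\noindent{\bf Theorem B.} {\it Under the hypotheses of Theorem A, every map from a finite $k$-dimensional complex to $\Omega M$ is homotopic to a map whose loops have length at most $C(n,D)\,k$.}
\medskip

We close by comparing this with earlier work. Gromov \cite{G1} proved a linear bound with a constant depending on the metric. Nabutovsky and Rotman \cite{NR} showed that the constant is governed by the length needed to contract short loops. Published bounds in terms of curvature assume positive Ricci curvature \cite{Ra}, or a lower volume bound together with stronger curvature hypotheses \cite{BCRS,WZ}. Our treatment of collapse is related to the diameter ratio theorem of Kapovitch and Wilking \cite{KW}. It adapts Gleason's lemmas and the induction on a Lie model used by Breuillard, Green and Tao \cite{BGT}.

\section{Proof of Theorem A and Corollaries 1, 2 and 3}

\subsection{Proof of Theorem A}
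Put $\beta_k=\dim H_k(\Omega M,\F)$ and fix $p\in M$. Let $n_T(p,y)$ be the number of geodesics from $p$ to $y$ of length $\leq T$. By Theorem B, the homology in degrees $\leq k$ of the space of paths from $p$ to $y$ is carried by paths of length $\leq Ck+D$. If $y$ is not conjugate to $p$, the Morse inequalities give
\[\beta_0+\dots+\beta_k\leq n_{Ck+D+1}(p,y).\]
Now integrate over $y$ and use the following consequence of Yomdin's theorem, due to Paternain \cite{P,Y}:
\[\limsup_{T\to\infty}\frac1T\log\int_Mn_T(p,y)\,dy\leq h_{top}(g).\]
This proves (1). Parts (2) and (3) follow from (1) and the next two lemmas.

\begin{Lemma}
Let $M$ be a simply connected finite complex of dimension $n$ with $0<R_\F\leq1$. Then
\[\dim H_*(M,\F)\leq(n+1)\Big(\frac{n+1}{R_\F}\Big)^{n3^n}.\]
\end{Lemma}

\begin{proof}
Let $b_k=\dim H_k(M,\F)$. In the Serre spectral sequence of the path fibration, $E^2_{k,q}$ has dimension $b_k\beta_q$, and $E^\infty_{k,q}=0$ for $k>0$. Hence for $k>0$
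\[b_k\beta_q\leq\sum_{j\geq2}\big(b_{k-j}\beta_{q+j-1}+b_{k+j}\beta_{q-j+1}\big).\]
Take $x>1/R_\F$, multiply by $x^{-q}$, sum over $q$ and divide by $\sum_q\beta_qx^{-q}$. We get
\begin{equation}\label{serre}
b_k\leq\sum_{j\geq2}\big(b_{k-j}\,x^{j-1}+b_{k+j}\,x^{1-j}\big).
\end{equation}
At most $n$ terms on the right are non-zero.

For $y>1$ let $k(y)$ be the least $k$ that maximizes $b_ky^{-k}$. This is a non-increasing function of $y$. Suppose that $y\geq y_0:=(n+1)/R_\F$ and $k(y)=k(y^3)=k>0$. Then $b_{k-j}\leq b_ky^{-3j}$ and $b_{k+j}\leq b_ky^j$. With $x=y^3$, every term in (\ref{serre}) is therefore at most $b_k/y$. This gives $y\leq n$, a contradiction.

So the sequence $k(y_0),k(y_0^3),k(y_0^9),\dots$ decreases strictly until it reaches zero, and $k(y_0^{3^n})=0$. This means that $b_k\leq y_0^{k3^n}$ for all $k$.
\end{proof}

The second lemma is the growth argument of F\'elix and Halperin \cite{FH}. We repeat it to check that the constant depends only on $n$.

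\begin{Lemma}
There is $\epsilon(n)>0$ such that $-\log R_\Q\geq\epsilon(n)$ for every closed simply connected $n$-manifold that is not rationally elliptic.
\end{Lemma}

\begin{proof}
Let $(\Lambda V,\partial)$ be the minimal model. We use two facts from \cite[\S\S29 and 33]{FHT}. First, for each $k\geq1$ there is $i$ with $k<i<k+n$ and $V^i\neq0$. Second, by the mapping theorem, every cocycle of word length $>n$ in the quotient model $\Lambda V^{\geq k}$ is a coboundary.

Let $U=V^k\oplus\dots\oplus V^{2k-2}$ and $N_k=\dim U$. The elements of $U$ are cocycles of $\Lambda V^{\geq k}$, so $\Lambda^{n+1}U$ consists of coboundaries. Project to $\Lambda U$ by killing the other generators. Then $\Lambda^{n+1}U$ lies in the ideal generated by the projections of the elements $\partial v$. If $\partial v$ has a non-zero component in $\Lambda^lU$, then $lk-1\leq\deg v\leq2(lk-1)-2$. Thus
\[\binom{N_k}{n+1}\leq\sum_{l=2}^{n+1}N_{lk-1}\,N_k^{\,n+1-l}.\]
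Put $c=(n+1)^{n+2}$. If $N_k\geq2c$, it follows that $N_{lk-1}/c\geq(N_k/c)^l$ for some $l\geq2$.

By the first fact there is $k_0=k_0(n)$ with $N_{k_0}\geq2c$. Iterating, we find arbitrarily large $k$ with $N_k\geq2^{k/k_0}$. Since $\dim V^i\leq\beta_{i-1}$, we may take $\epsilon(n)=(\log2)/2k_0$.
\end{proof}

\subsection{Proof of Corollary 1}
By Cheeger and Gromoll \cite{CG}, the universal covering is isometric to $N\times\re^k$ with $N$ compact, and a finite covering of $M$ is diffeomorphic to $N\times T^k$. Hence
\[\dim H_*(M,\Q)\leq2^k\dim H_*(N,\Q).\]
The unit sphere bundle of $N$ is a compact invariant set for the geodesic flow of the universal covering, so $h_{top}(N)\leq h_{top}(g)$. A rationally elliptic $m$-manifold has total rational Betti number at most $2^m$ \cite{Ha}. By Theorem A and scaling, it now suffices to show that $\operatorname{diam}N\leq C(n)\,d$.

By \cite[Corollary 2]{KW}, $\pi_1(M)$ has a nilpotent subgroup of class $\leq n$ and index bounded in terms of $n$. The quotient of $N$ by the induced action of this subgroup has diameter $\leq C'(n)\,d$.

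If the claim fails, rescale to $\operatorname{diam}N=1$ and pass to an equivariant Gromov--Hausdorff limit. We obtain a Ricci limit space of diameter one on which a compact nilpotent group acts transitively. This group is a Lie group \cite{CN}, so the limit is a torus of positive dimension. But a manifold that is a limit of compact simply connected length spaces is simply connected \cite{G3}. \qed

\subsection{Proof of Corollaries 2 and 3}
Applying (2) to $\Q$ and to all prime fields bounds the number of generators of $H_*(M,\Z)$. For $n\geq6$, Smale \cite{Sm} gives a Morse function with at most twice that number of critical points. For $n=4$, there are finitely many unimodular forms of bounded rank, and Freedman's classification \cite{Fr} applies. Corollary 3 follows from (3), since a $K3$ surface is not rationally elliptic. \qed

\section{Proof of Theorem B}

We rescale so that $d\leq1$ and $r\geq-\kappa g$, where $\kappa=(n-1)D^2$. Paths are rectifiable, and reparametrizations are ignored. We write $|\alpha|$ for the length of $\alpha$ and $\bar\alpha$ for its reverse.

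We write $\alpha\sim_L\beta$ if $\alpha$ and $\beta$ are homotopic, with fixed endpoints, through paths of length $\leq L$. For fixed $L$ this relation is transitive. Concatenating both sides with a path $\mu$ increases $L$ by $|\mu|$. Let $|\alpha|_L$ be the infimum of $|\beta|$ over all $\beta\sim_L\alpha$.

\begin{Proposition}\label{contract}
There is $L=L(n,\kappa)\geq3$ such that every loop of length $\leq3$ is $\sim_L$ to a constant loop.
\end{Proposition}

\subsection{Families of loops}
We first deduce Theorem B from the proposition, combining Gromov's general position argument with the idea of \cite{NR}.

Take a fine triangulation with $p$ as a vertex, and let $\Sigma$ be the dual $(n-2)$-skeleton. Join each vertex to $p$ by a minimal geodesic. By the proposition, this choice extends continuously over the edges, with lengths $\leq L+2$. The set $M\setminus\Sigma$ deformation retracts to the $1$-skeleton along short paths. We thus obtain paths $\sigma_x$ from $x$ to $p$, continuous in $x\in M\setminus\Sigma$, with $|\sigma_x|\leq L+3$ and $\sigma_p$ constant.

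Let $\mu$ be a segment of length $\leq1$ from $x$ to $y$ that misses $\Sigma$. Contract the loop $\bar\sigma_x\mu\sigma_y$ by first shrinking $\mu$ to $x$ and then retracting $\bar\sigma_x\sigma_x$. Call the resulting loops $\Lambda(\mu,a)$, where $a=1$ gives the original loop and $a=0$ the constant one. They have length $\leq2L+7$.

Now consider a family of loops parametrized by a finite $k$-complex $S$. We may assume that the loops are broken geodesics with vertices $x_j$ and short segments $\mu_j=[x_{j-1},x_j]$. The condition $\mu_j\cap\Sigma\neq\emptyset$ is closed and has codimension at least one in $(x_{j-1},x_j)$. Segments whose indices have the same parity involve different vertices. So after a perturbation, each loop has at most $2k$ segments that meet $\Sigma$.

Choose continuous functions $a_j,b_j:S\to[0,1]$ as follows.
\begin{itemize}
\item $a_j=1$ near the set where $\mu_j$ meets $\Sigma$, and at most $2k$ of the $a_j$ are non-zero at any point.
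\item $b_j=0$ near the set where $x_j\in\Sigma$, and $b_j=1$ wherever $a_j<1$ or $a_{j+1}<1$.\end{itemize}
Put $\tau_j=\sigma_{x_j}|_{[0,b_j]}$, a constant path if $b_j=0$. Replace $\mu_j$ by $\bar\tau_{j-1}\mu_j\tau_j$ where $a_j=1$, and by $\Lambda(\mu_j,a_j)$ where $a_j<1$. The pieces concatenate to a continuous family of loops of length $\leq2k(2L+7)$. Raising all $a_j$ to $1$ and then lowering all $b_j$ to $0$ deforms it to the original family.

The rest of the section proves Proposition \ref{contract}.

\subsection{A covering lemma}
We cannot apply volume comparison directly to the classes of $\sim_L$, because they do not form a covering space. We use instead a maximum principle in the spirit of Cheeger and Yau \cite{CY}.

\begin{Lemma}\label{cover}
Let $0<2\eta\leq R$. There are paths $\gamma_1,\dots,\gamma_k$ from $p$ of length $\leq R$, with $k\leq k(n,\kappa,R,\eta)$, with the following property. Every path $\gamma$ from $p$ of length $\leq R$ satisfies $\gamma\sim_{5R}\gamma_j\beta$ for some $j$ and some $\beta$ with $|\beta|\leq2\eta$.
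\end{Lemma}

\begin{proof}
It suffices to show that if $k$ is large, then among any $k$ paths from $p$ of length $\leq R$ there are two for which $\bar\gamma_j\gamma_l$ is $\sim_{4R}$ to a path of length $\leq2\eta$.

Consider tuples $(\alpha_j)_{j\in J}$, with $J\subset\{1,\dots,k\}$, where $\alpha_j$ runs from the endpoint of $\gamma_j$ to a common point $x$. Call a tuple admissible if it can be reached from $(\bar\gamma_j)_{j\in J}$ by a deformation through such tuples, with $x$ free and all lengths $\leq2R$. For an integer $m$ to be chosen, put
\[f(E)=(4R^2-E)^m,\qquad\Phi=\sum_{j\in J}f(|\alpha_j|^2).\]
The supremum of $\Phi$ over admissible tuples is at least $kf(R^2)$. It is attained: straighten a maximizing sequence to broken geodesics, pass to a limit, and discard the paths of limiting length $2R$. At a maximum, each $\alpha_j:[0,1]\to M$ is a geodesic of length $<2R$.

For small $v\in T_xM$, let $v(t)$ be its parallel extension along $\alpha_j$. Let $E_j(v)$ be the integral of the squared speed of $t\mapsto\exp_{\alpha_j(t)}(tv(t))$. These paths form an admissible tuple ending at $\exp_xv$, so $\sum f(E_j)$ has a local maximum at $v=0$. There the variation formulas give $|\nabla E_j|^2=4E_j$ and
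\[\Delta E_j=2n-2\int_0^1t^2\,r(\dot\alpha_j,\dot\alpha_j)\,dt\leq A:=2n+3\kappa R^2.\]
Therefore
\[\Delta f(E_j)\geq m(4R^2-E_j)^{m-2}\big(4(m-1)E_j-4R^2A\big).\]
Choose $m$ so large that the right side is at least $f(E_j)$ whenever $E_j\geq\eta^2$. For $E_j<\eta^2$ it is at least $f(E_j)-c$, where $c=c(n,\kappa,R,\eta)$. Summing,
\[0\geq kf(R^2)-c\,\#\{j:|\alpha_j|<\eta\}.\]
For large $k$, two of the paths, say $\alpha_j$ and $\alpha_l$, are shorter than $\eta$. The deformation of tuples gives $\bar\gamma_j\gamma_l\sim_{4R}\alpha_j\bar\alpha_l$.
\end{proof}

Suppose from now on that the proposition is false. Then there are manifolds $(M_i,p_i)$ as above, each with a loop at $p_i$ of length $\leq3$ that is not $\sim_i$ to a constant. Fix a non-principal ultrafilter. Limits, and the words ``almost all $i$'', refer to it.

\begin{Lemma}\label{stable}
Given $R,\eta>0$ there is $L$ with the following property. For each $L'\geq L$ and almost all $i$, every path $\alpha$ in $M_i$ with $|\alpha|\leq R$ satisfies $|\alpha|_L\leq|\alpha|_{L'}+\eta$.
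\end{Lemma}

\begin{proof}
Let $\sigma$ be a minimal geodesic from $p_i$ to the initial point of $\alpha$, and apply Lemma \ref{cover} to $\sigma$ and $\sigma\alpha$. We get $\alpha\sim_{L_0}\bar\beta\,\bar\gamma_j\gamma_l\,\beta'$ with $|\beta|,|\beta'|\leq\eta/5$. Here $L_0$ and the number of paths $\gamma_j$ are bounded independently of $i$.

There are finitely many functions $L\mapsto\lim_i|\bar\gamma_j\gamma_l|_L$, and each is non-increasing. For all large $L$ they are within $\eta/10$ of their infima. The lemma follows.
\end{proof}

\subsection{Local coverings}

\begin{Lemma}\label{local}
For every $\rho$ there is $L_\rho$ such that, for almost all $i$, there is a local isometry $(X,o)\to(M_i,p_i)$ from a connected manifold with these properties:
\begin{enumerate}
\item[(a)] every path from $p_i$ of length $\leq\rho$ lifts to a path from $o$;
\item[(b)] if two such lifts end at the same point, the paths are $\sim_{L_\rho}$.
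\end{enumerate}
\end{Lemma}

By (a), the closed $\rho$-ball about $o$ is compact, and paths that are $\sim_\rho$ have lifts with the same endpoint.

\begin{proof}
Cover $M_i$ by finitely many open balls, one centred at $p_i$, of radius much smaller than $1$ and than the convexity radius. Form a graph by joining the centres of intersecting balls by segments. To get a {\it shadow} of a path from $p_i$, cut it into arcs that lie in single balls and join the successive centres, starting at $p_i$.

Let $H$ be the subgroup of the fundamental group of the graph generated by the loops $u\tau\bar u$, where $u$ is a shadow of a path of length $\leq\rho$ and $\tau$ is a triangle of the graph at the endpoint of $u$. In the covering graph of $H$, take a copy of the appropriate ball for each vertex reached by such a shadow. Glue the copies at adjacent vertices along their overlap. Triangles close up at these vertices, so the gluing is transitive. The result is a manifold $X$ satisfying (a).

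Suppose the lifts of $\gamma$ and $\gamma'$ end at the same point. Then these paths have shadows $u,u'$ such that $u\bar u'$ is a product $k_1\cdots k_m$ of generators of $H$. So the edge path
\[w=\bar u\,k_1\cdots k_m\,u'\]
reduces to the empty path by successive deletions of pairs $s\bar s$.

Put $\rho_1=\rho+1$. Using the shadowed paths, choose for each position $j$ in $w$ a path $c_j$ from $p_i$ to that vertex, so that $|c_j|\leq\rho_1$ and $c_{j-1}s_j\sim_{\rho_1+1}c_j$, where $s_j$ is the $j$th edge. The first and last $c_j$ are $\gamma$ and $\gamma'$, each followed by the same short segment.

The path $w$ may be very long, so we shorten it as we read it. Put $R=2\rho_1+1$. Take $L\geq10R$ from Lemma \ref{stable}, for paths of length $\leq R+1$ and $\eta=1/2$. Put $L'=L+R+1$ and write $\sim$ for $\sim_{L'}$. If $|\alpha|\leq R+1$ and $|\alpha|_{L'}\leq2\rho_1$, choose $\alpha^*\sim_L\alpha$ with $|\alpha^*|\leq R$. For all other $\alpha$ put $\alpha^*=\alpha$.

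For edge paths $v$, define $\lambda(v)$ by $\lambda(vs)=(\lambda(v)s)^*$, starting from the constant path. Call $v$ {\it good} if $|\lambda(v)|\leq R$ and $|\lambda(v)|_{L'}\leq2\rho_1$. If all proper initial subpaths of $v$ are good, the second condition implies the first.

If all proper initial subpaths of $v_1v_2$ and of $\bar v_2$ are good, then
\begin{equation}\label{split}
\lambda(v_1v_2)\sim\lambda(v_1)\,\overline{\lambda(\bar v_2)}.
\end{equation}
To see this, move the break point one edge at a time, using
\[\lambda(vs)\,\overline{\lambda(\bar v')}\sim\lambda(v)\,s\,\overline{\lambda(\bar v')}\sim\lambda(v)\,\overline{\lambda(\bar v'\bar s)}.\]
Every step uses the same bound $L'$, so the number of steps does not matter.

Let $v_{ab}$ be the subpath of $w$ from position $a$ to position $b$. The same argument applies to the paths $\lambda(v_{aj})\bar c_jc_b$ for $a\leq j\leq b$. By induction on $b-a$, it shows that $\lambda(v_{ab})\sim\bar c_ac_b$ and that $v_{ab}$ is good. The same holds for $\bar w$.

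Now suppose that all subpaths of an edge path and of its reverse are good, and delete a pair $s\bar s$. A subpath $v_1s\bar sv_2$ becomes $v_1v_2$. By induction on length, the proper initial subpaths of $v_1v_2$ are good. Then (\ref{split}) gives
\[\lambda(v_1v_2)\sim\lambda(v_1)\overline{\lambda(\bar v_2)}\sim\lambda(v_1s\bar s)\overline{\lambda(\bar v_2)}\sim\lambda(v_1s\bar sv_2).\]
So all subpaths remain good, and $\lambda$ of the whole path keeps its class. After all the deletions we conclude that $\lambda(w)$ is $\sim$ to a constant path. Since $\lambda(w)\sim\bar c_ac_b$ for the first and last positions $a$ and $b$, this proves (b).
\end{proof}

\subsection{The limit group}
Call a sequence of paths from the points $p_i$ {\it bounded} if their lengths are bounded. For bounded paths put
\[d_Y(\gamma,\gamma')=\inf_L\,\lim_i|\bar\gamma_i\gamma_i'|_L,\]
and let $Y$ be the associated metric space.

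Suppose $|\gamma|,|\gamma'|\leq R\leq\rho/3$. In the manifold $X$ of Lemma \ref{local}, the distance between the endpoints of their lifts lies between $|\bar\gamma\gamma'|_{L_\rho+R}$ and $|\bar\gamma\gamma'|_{\rho-R}$. By Lemma \ref{stable}, these distances approximate $d_Y$ uniformly as $\rho\to\infty$. A diagonal choice therefore gives local coverings $(X_i,o_i)$, with $\rho_i\to\infty$, that converge to $Y$.

By Colding and Naber \cite{CN}, the isometry group of a pointed limit of $n$-manifolds with a uniform lower Ricci bound is a Lie group. Their proof is local, and applies because the closed $\rho_i$-balls of $X_i$ are compact; compare \cite[\S3]{PW}. Alternatively, $Y$ is an RCD space and one may quote \cite{GS,So}.

Let $\G$ be the group of bounded loops, where two are identified if they are $\sim_L$ for some $L$ and almost all $i$. Let $\G_R$ be the set of classes of loops of length $\leq R$. Concatenation on the left gives an isometric action of $\G$ on $Y$. Let $\hat G$ be the closure of its image and $\theta:\G\to\hat G$ the homomorphism.

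As in equivariant Gromov--Hausdorff convergence, there are maps $\theta_i$ from loops in $M_i$ to $\hat G$ such that $\theta(g)=\lim\theta_i(g_i)$ for all bounded loops. One chooses $\theta_i(g_i)$ to match the effect of $g_i$ on larger and larger finite nets.

Simple connectivity is used through the following observation.

\begin{Lemma}\label{trivial}
Let $c$ be a homomorphism from $\G$ to the ultrapower of a group. If $c$ is induced, on loops of length $\leq10$, by a sequence of maps $c_i$, then $c$ is trivial.
\end{Lemma}

\begin{proof}
For almost all $i$, the map $c_i$ is multiplicative where defined and constant on the classes of $\sim_{10}$; otherwise we could choose a sequence violating this. Take a fine triangulation of $M_i$, and close up each edge to a loop by minimal geodesics to $p_i$. The values of $c_i$ on these loops satisfy the triangle relations, so they define a homomorphism on $\pi_1(M_i)=1$. Hence these values are trivial.

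Given a loop of length $\leq3$, close up its initial segments in the same way. Successive ones differ by an edge loop, so $c_i$ is trivial on the given loop. Finally, $\G_3$ generates $\G$.
\end{proof}

Applying the lemma to the group of components of $\hat G$ shows that $\hat G$ is connected.

Moreover $\hat G$ is not compact. Otherwise $Y$ would be bounded. For a fixed large $\rho$ and almost all $i$, the manifold $X$ of Lemma \ref{local} would then be compact, hence a covering of $M_i$, hence equal to $M_i$. By (b), all loops at $p_i$ of length $\leq3$ would be $\sim_{L_\rho}$ to a constant, contrary to assumption.

\subsection{Models}
We now use the usual language of ultraproducts. A set is {\it internal} if it is given by a sequence of sets. Induction over hyperintegers is valid for internal statements. A hyperreal is {\it limited} if it is bounded by a real number, and $\st$ denotes its standard part.

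Call a subgroup $H\subset\G$ {\it definable} if, for each $R$, the loops of length $\leq R$ with class in $H$ form an internal set. Write $Z=H\backslash\G$, with base point $o$, and $Z_R=o\G_R$. In each $M_i$, the loops of length $\leq R$ fall into finitely many classes of $\sim_{R+1}$. So $Z_R$ is hyperfinite. The right action of $\G$ is internal on each $Z_R$ and preserves cardinalities.

A {\it model} is a triple $(H,\theta,G)$ such that:
\begin{enumerate}
\item[(i)] $G$ is a non-trivial connected Lie group with no non-trivial compact normal subgroup;
\item[(ii)] $\theta:\G\to G$ is a homomorphism of the form $\lim\theta_i$, with dense image, and each $\theta(\G_R)$ is relatively compact;
\item[(iii)] $H\subset\ker\theta$ is definable;
\item[(iv)] for each compact $K\subset G$ there is $R$ such that every element of $\theta^{-1}(K)$ acts on $Z$ as some element of $\G_R$.
\end{enumerate}
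We also regard $\theta$ as a map on $Z$. The subgroup $H$ need not be normal.

A model exists. Let $G$ be the quotient of $\hat G$ by its maximal compact normal subgroup, and let $H$ consist of the loops whose lifts to $X_i$ are closed. Condition (iv) holds because loops that move the base point of $Y$ by less than $R$ lie in $\G_R$. We shall show that no model exists.

Fix a model. An internal word in loops of uniformly bounded length may have an unlimited number of letters. Call it {\it tame} if its initial subwords keep $o$ in some $Z_R$.

\begin{Lemma}\label{tame}
A tame word acts on all of $Z$ as an element of $\G$. Products and inverses of tame words are tame.
\end{Lemma}

\begin{proof}
By (iv) there is $R_0$ such that every $g$ with $og\in Z_R$ acts as an element of $\G_{R_0}$. For fixed $R'$, acting in the same way on $Z_{R'}$ is an internal relation. By internal induction, each initial subword acts on $Z_{R'}$ as a loop of length $\leq R_0$. By countable saturation, one loop serves for all $R'$. Both assertions follow.
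\end{proof}

In particular $\theta$ is defined on tame words. Choose a norm on the Lie algebra $\mathfrak g$ and put $U_t=\exp\{|X|\leq t\}$. Scale the norm so that $\exp$ is an embedding on $\{|X|\leq10\}$ and $U_1^3\subset U_4$. Choose an internal set $B$ with
\[\theta^{-1}(\operatorname{int}U_1)\subset B\subset\theta^{-1}(U_1)\subset Z.\]
The {\it escape time} $e(g)$ is the least hyperinteger $j>0$ with $og^j\notin B$, or $\infty$ if there is none. By (iv) and hyperfiniteness, there is a largest value $N$ of $e$ other than $\infty$. It is unlimited, because $\theta(\G)$ has non-trivial elements arbitrarily near the identity.

Let $V$ be the set of $g\in\G$ for which $N/e(g)$ is limited; this includes the case $e(g)=\infty$. For $g\in V$ we have $\theta(g)=1$, and $t\mapsto\theta(g^{\lfloor tN\rfloor})$ is a homomorphism $\re\to G$. It maps an interval into $U_1$, so it is continuous. Write it as $\exp(tX_g)$. Then $|X_g|=\st(N/e(g))$, so that
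\begin{equation}\label{gap}
X_g=0\ \text{ if }e(g)=\infty,\qquad|X_g|\geq1\ \text{ otherwise.}
\end{equation}
By Lemma \ref{tame}, $V$ is closed under inversion and conjugation, and $X_{hgh^{-1}}=\operatorname{Ad}_{\theta(h)}X_g$. The next lemma is a form of Gleason's convolution argument; compare \cite[\S8]{BGT}.

\begin{Lemma}\label{gleason}
$V$ is a subgroup, and $g\mapsto X_g$ is a homomorphism to $(\mathfrak g,+)$.
\end{Lemma}

\begin{proof}
Let $g,g'\in V$ and $Q=\{g^{\pm1},g'^{\pm1}\}$. Let $m\leq N$ be the largest hyperinteger such that all words of length $\leq m$ in $Q$ send $o$ into $B$. It is unlimited. Words of length $\leq km$ are tame for every standard $k$. Put $\mu=\st(m/N)$.

Let $\ell(z)$ be the least length of a word in $Q$ taking a point of $B$ to $z$, and put $\psi(z)=\max\{0,1-\ell(z)/m\}$. Then $\psi=1$ on $B$, its support lies in $\theta^{-1}(U_1^2)$, and $|\psi(zq)-\psi(z)|\leq1/m$ for $q\in Q$.

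Let $\varphi\geq0$ be a smooth function on $G$, supported in $\operatorname{int}U_1$, with $\varphi(1)>0$. Let $\phi\geq0$ be an internal function supported in $B$ with $\st\phi=\varphi\circ\theta$. For a tame word $w$ define
\begin{align*}
\Psi(w)&=\frac1{\#B}\sum_z\phi(zw^{-1})\,\psi(z),\\
D_q(w)&=m\big(\Psi(wq)-\Psi(w)\big)=\frac1{\#B}\sum_z\phi(zw^{-1})\,m\big(\psi(zq)-\psi(z)\big).
\end{align*}
By density, finitely many right translates of the preimage in $Z$ of a non-empty open set cover the preimage of any compact set. Hence counting measure divided by $\#B$ is limited on the support of $\psi$, and $\st\Psi(1)>0$.

The standard parts of $\Psi$ and $D_q$ are thus convolutions of $\varphi$ with finite signed measures of compact support. They are smooth functions of $\theta(w)$, which we denote by the same letters. Since $\Psi$ vanishes outside $U_1^3$,
\begin{equation}\label{bump}
\Psi(1)>0,\qquad\Psi(\exp5X)=0\quad\text{if }|X|=1.
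\end{equation}
Summing $D_q(wq^j)/m$ over $0\leq j<tm$ gives
\[\Psi(x\exp(t\mu X_q))-\Psi(x)=\int_0^tD_q(x\exp(s\mu X_q))\,ds.\]
So $D_q=\mu X_q\Psi$, where $X_q$ acts as a left invariant vector field.

Suppose $\mu=0$. Then $D_q=0$ on $G$ for all $q\in Q$. Telescoping shows that $\Psi(\theta(w))=\Psi(1)$ for every word $w$ in $Q$ of length $\leq5(m+1)$. Since $m<N$, some word $w$ of length $m+1$ sends $o$ out of $B$. Then $\theta(w)=\exp X$ with $|X|=1$, and $w^5$ contradicts (\ref{bump}).

Hence $\mu>0$, and so $gg'\in V$. The formula $D_q=\mu X_q\Psi$ holds for $q=gg'$ by the same proof. Also $D_{gg'}=D_g+D_{g'}$, because $\theta(g)=1$. So $X_{gg'}-X_g-X_{g'}$ annihilates $\Psi$, and it vanishes by (\ref{bump}).
\end{proof}

\subsection{End of the proof}
Take a model with $\dim G$ minimal. By Lemma \ref{gleason} and (\ref{gap}), the vectors $X_g$ form a discrete subgroup of $\mathfrak g$. It is invariant under $\operatorname{Ad}G$, and $G$ is connected, so it is fixed pointwise. The kernel
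\[\mathcal N=\{g:e(g)=\infty\}\]
is a definable normal subgroup of $\G$, with $H\subset\mathcal N\subset\ker\theta$.

Choose $z\in\G$ with $e(z)=N$. Then $z$ is central modulo $\mathcal N$, and $P=\exp(\re X_z)$ is a non-trivial central subgroup of $G$. A one-parameter subgroup is either closed and isomorphic to $\re$, or has compact closure. By (i), $P$ is of the first kind.

By internal induction, the tame powers $z^j$, with $j/N$ limited, form a central subgroup of $\G/\mathcal N$. Let $H'$ be its preimage in $\G$. Then $H'$ is normal and $\theta(H')=P$. It is definable, because $\theta(z^j)=\exp(\st(j/N)X_z)$ leaves every compact set as $\st|j/N|$ grows.

Suppose $G/P$ is not compact, and let $G'$ be its quotient by its maximal compact normal subgroup. The preimage in $\G$ of a compact subset of $G'$ lies in $H'\theta^{-1}(K)$ for some compact $K\subset G$. So $H'$ and $G'$ give a model of smaller dimension, which is impossible. Thus $G/P$ is compact. As $P$ is central, $G$ is the product of $\re$ and a compact group, and (i) gives $G=\re$.

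Finally, use the maps $\theta_i$ to choose $Z^+\subset Z$ that meets each $Z_R$ in an internal set, contains $\{\theta>1\}$ and misses $\{\theta<-1\}$. By (iv), both sets in the formula
\[c(g)=\#(Z^+g^{-1}\setminus Z^+)-\#(Z^+\setminus Z^+g^{-1})\]
lie in some $Z_R$, uniformly for $g\in\G_{10}$. So $c$ is a homomorphism from $\G$ to the hyperintegers, and it is internal on loops of length $\leq10$. If $\theta(g)>2$, the second set is empty and the first is not, so $c(g)>0$. This contradicts Lemma \ref{trivial}, and completes the proof of Proposition \ref{contract} and Theorem B. \qed

\begin{thebibliography}{99}
\bibitem{Ba} I. Babenko, {\it Topological entropy of geodesic flows on simply connected manifolds, and related problems}, Izv. Math. 61 (1997).
\bibitem{BCRS} I. Beach, H. Contreras Peruyero, R. Rotman, C. Searle, {\it Linear bounds for the lengths of geodesics on manifolds with curvature bounded below}, arXiv:2410.10975.
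\bibitem{BB} M. Berger, R. Bott, {\it Sur les vari\'et\'es \`a courbure strictement positive}, Topology 1 (1962).
\bibitem{BGT} E. Breuillard, B. Green, T. Tao, {\it The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).
\bibitem{CG} J. Cheeger, D. Gromoll, {\it The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).
\bibitem{CY} J. Cheeger, S.-T. Yau, {\it A lower bound for the heat kernel}, Comm. Pure Appl. Math. 34 (1981).
\bibitem{CN} T. Colding, A. Naber, {\it Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).
\bibitem{FH} Y. F\'elix, S. Halperin, {\it Rational L.-S. category and its applications}, Trans. Amer. Math. Soc. 273 (1982).
\bibitem{FHT} Y. F\'elix, S. Halperin, J.-C. Thomas, {\it Rational homotopy theory}, Springer, 2001.
\bibitem{FT} Y. F\'elix, J.-C. Thomas, {\it The radius of convergence of Poincar\'e series of loop spaces}, Invent. Math. 68 (1982).
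\bibitem{Fr} M. Freedman, {\it The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).
\bibitem{G1} M. Gromov, {\it Homotopical effects of dilatation}, J. Differential Geom. 13 (1978).
\bibitem{G2} M. Gromov, {\it Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981).
\bibitem{G3} M. Gromov, {\it Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.
\bibitem{GS} L. Guijarro, J. Santos-Rodr\'{\i}guez, {\it On the isometry group of $RCD^*(K,N)$-spaces}, Manuscripta Math. 158 (2019).
\bibitem{Ha} S. Halperin, {\it Rational homotopy and torus actions}, in: Aspects of topology, Cambridge Univ. Press, 1985.
\bibitem{KW} V. Kapovitch, B. Wilking, {\it Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
\bibitem{NR} A. Nabutovsky, R. Rotman, {\it Length of geodesics and quantitative Morse theory on loop spaces}, Geom. Funct. Anal. 23 (2013).
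\bibitem{PW} J. Pan, J. Wang, {\it Some topological results of Ricci limit spaces}, arXiv:2103.11344.
\bibitem{P} G. P. Paternain, {\it Geodesic flows}, Birkh\"auser, 1999.
\bibitem{PP} G. P. Paternain, J. Petean, {\it Einstein manifolds of non-negative sectional curvature and entropy}, arXiv:math/0002188.
\bibitem{Ra} H.-B. Rademacher, {\it Upper bounds for the critical values of homology classes of loops}, arXiv:2203.14051.
\bibitem{SY} J.-P. Sha, D. Yang, {\it Examples of manifolds of positive Ricci curvature}, J. Differential Geom. 29 (1989).
\bibitem{Sm} S. Smale, {\it On the structure of manifolds}, Amer. J. Math. 84 (1962).
\bibitem{So} G. Sosa, {\it The isometry group of an $RCD^*$ space is Lie}, Potential Anal. 49 (2018).
\bibitem{WZ} N. Wu, Z. Zhu, {\it Length of a shortest closed geodesic in manifolds of dimension four}, arXiv:1702.07033.
\bibitem{Y} Y. Yomdin, {\it Volume growth and entropy}, Israel J. Math. 57 (1987).
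\end{thebibliography}

\end{document}
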